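\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\pa}{\partial}
\newcommand{\ve}{\varepsilon}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}
\newcommand{\fK}{\mathfrak K}
\newcommand{\fG}{\mathfrak G}
\newcommand{\ff}{\mathbf f}
\newcommand{\sd}{\mathsf d}
\newcommand{\sfp}{\mathsf p}
\newcommand{\la}{\langle}
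\newcommand{\ra}{\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\allowdisplaybreaks

\begin{document}

\title[SMCF in the critical Sobolev space]{Global solutions in the critical Sobolev space of the skew mean curvature flow in $\R^d$: $d\ge2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the skew mean curvature flow in $\R^{d+2}$ has a global solution whenever the initial curvature is small in the scale-invariant Sobolev space $\dot H^{d/2-1}$, for every $d\ge2$, and that regular data remain regular. For $d\ge3$ the flow is globally well-posed at this regularity, which removes the Besov summability required in earlier work. For $d=2$ the result applies to every complete noncompact surface of small total curvature. The proof uses a parametrization in which the metric is exactly quadratic in the second derivatives of the immersion, together with bilinear and interaction Morawetz estimates for one linear equation that governs the curvature, its gradient and the variations of the flow.
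\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The normal planes of an oriented submanifold of codimension two carry a rotation $J$ by a right angle. The \emph{skew mean curvature flow} (SMCF) moves the submanifold along its rotated mean curvature vector. For immersions $F(t):\R^d\to\R^{d+2}$ it reads
\begin{equation}\label{smcf}
(\pa_tF)^\perp=JH,\qquad F(0)=F_0 .
\end{equation}
When $d=1$ this is the vortex filament equation, which Hasimoto \cite{Ha} linked to the cubic Schr\"odinger equation. When $d\ge2$ it models vortex membranes \cite{Kh} and is a quasilinear Schr\"odinger system. We ask whether a plane is stable under perturbations that are small only in the scale-invariant Sobolev norm.

\subsection{Scaling and gauge freedom}
The symmetry $F\mapsto\mu^{-1}F(\mu^2t,\mu x)$ preserves $\|\pa^2F\|_{\dot H^s}$ for
\[
s=\tfrac d2-1 .
\]
For surfaces this norm measures the total curvature. Equation \eqref{smcf} leaves both the parametrization and the normal frame free. At this regularity $\pa F$ need not be continuous, so we cannot work with graphs.

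\subsection{Known results}
The local theory is due to Song--Sun \cite{SS} and Song \cite{So} for compact submanifolds, and to Huang--Tataru \cite{HT1,HT2,HT3} at low regularity. Global results above scaling were obtained by Li \cite{Li} and Huang--Li--Tataru \cite{HLT}. Ifrim--Tataru \cite{IT} treated general cubic quasilinear Schr\"odinger equations.

Lai--Shao--Zhang--Zhou \cite{LSZZ} reached the scaling exponent, proving global well-posedness for small curvature in the Besov space $\dot B^s_{2,1}$ when $d\ge5$. Shao--Zhang--Zhou \cite{SZZ1} extended this to $d\ge3$, again in $\dot B^s_{2,1}$. For $d=2$, Zhang--Zhou \cite{ZZ} proved a priori bounds on a unit time interval for curvature small in $H^\delta$, $\delta>0$. Shao--Zhang--Zhou \cite{SZZ2} then showed that, on a unit interval and for small $H^\varrho$ curvature, the smooth flow of surfaces extends continuously when $\varrho_c\le\varrho<1/2$, where $\varrho_c=(\sqrt{89}-7)/10$. For $0<\varrho<\varrho_c$ they found data with several limit solutions.

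We treat $\dot H^s$, globally in time, for all $d\ge2$. The analogue for Schr\"odinger maps is the theorem of Bejenaru--Ionescu--Kenig--Tataru \cite{BIKT}.

\subsection{The harmonic map/Coulomb formulation}
Write $F_\alpha=\pa_\alpha F$ and $g=I+h$ for the induced metric. Given an oriented orthonormal normal frame $(\mathsf n_1,\mathsf n_2)$, put
\[
m=\mathsf n_1+i\mathsf n_2,\quad \lambda_{\alpha\beta}=F_{\alpha\beta}\cdot m,\quad \psi=g^{\alpha\beta}\lambda_{\alpha\beta},\quad A=\pa\mathsf n_1\cdot\mathsf n_2,\quad B=\pa_t\mathsf n_1\cdot\mathsf n_2 .
\]
The dot product is complex bilinear. Let $\nabla$ be the covariant derivative including $iA$, let $\Delta^A=\nabla^\alpha\nabla_\alpha$, and let $\Delta$ be the flat Laplacian. The structure and Codazzi equations are
\begin{equation}\label{str}
F_{\alpha\beta}=\Gamma^\gamma_{\alpha\beta}F_\gamma+\Re(\lambda_{\alpha\beta}\bar m),\quad
\pa_\alpha m=-iA_\alpha m-\lambda_\alpha^\gamma F_\gamma,\quad
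\nabla_\alpha\lambda_{\beta\gamma}=\nabla_\beta\lambda_{\alpha\gamma}.
\end{equation}
Write $\pa_tF=JH+V^\gamma F_\gamma$, $U=B-V^\gamma A_\gamma$ and $D_t=\pa_t-\mathrm{Lie}_V+iU$. The evolution equations (see \cite{HT1,LSZZ}) are
\begin{gather}
(\pa_t-\mathrm{Lie}_V)g=2\Im(\psi\bar\lambda),\qquad
(\pa_t-\mathrm{Lie}_V)A_\alpha-\pa_\alpha U=\Re(\bar\lambda^\gamma_\alpha\nabla_\gamma\psi),\label{evgA}\\
D_t\lambda_{\alpha\beta}=i\nabla_\alpha\nabla_\beta\psi+\Im(\psi\bar\lambda_\beta^\gamma)\lambda_{\alpha\gamma}.\notag
\end{gather}
Let $\cQ$ denote any null form $\lambda_{\alpha\beta}\bar\lambda_{\gamma\delta}-\lambda_{\gamma\beta}\bar\lambda_{\alpha\delta}$. The Riemann tensor, the normal curvature and $\Im(\psi\bar\lambda)$ are sums of contractions of null forms. Commuting derivatives and using Codazzi therefore gives
\begin{equation}\label{evl}
D_t\lambda=i\Delta^A\lambda+\cQ*\lambda ,
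\end{equation}
where $*$ denotes contractions with $g$.

We impose the gauge conditions
\begin{equation}\label{gauge}
\cG_\beta h:=\pa_\alpha h_{\alpha\beta}-\tfrac12\pa_\beta h_{\alpha\alpha}=\Delta F\cdot F_\beta=0,\qquad \pa_\alpha A_\alpha=0 .
\end{equation}
The first says that $F$ is a harmonic map from flat $\R^d$ to its image. It holds for conformal parametrizations when $d=2$. In this gauge
\begin{equation}\label{ell}
\Delta h_{\alpha\beta}=2(F_{\alpha\gamma}\cdot F_{\beta\gamma}-\Delta F\cdot F_{\alpha\beta}),\qquad
\Delta A_\beta=\pa_\alpha\Im(\pa_\alpha m\cdot\pa_\beta\bar m),
\end{equation}
with constant coefficients and no higher-order terms.

\subsection{Balance laws and structural features used in the proof}
Our space-time estimates come from the mass and momentum balance laws, in the two-particle form of \cite{CKSTT,CGT,PV}. This method was brought to quasilinear equations in \cite{IT} and, through Zhou's div-curl lemma, to the SMCF in \cite{LSZZ,SZZ1,ZZ}. Three features let us close it with only $\ell^2$ summability.

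First, \eqref{ell} is exactly quadratic, so $\ell^2$ control of the curvature gives $\ell^1$ control of the metric. The high--high interactions in $h$ also gain two output derivatives, which is essential for $d=2$. Such compensation goes back to M\"uller--\v Sver\'ak \cite{MS} and H\'elein \cite{He}. The derivative hidden in $\cQ$ was exploited in \cite{LSZZ,SZZ1,ZZ}.

Second, for a wave of frequency $\rho$ we split each coefficient according to the frequencies of the factors that \emph{generate} it. The low part is bounded pointwise by one function $\fK_\rho$ which is integrable along the wave. The high part lies in the dual of the interaction Morawetz space.

Third, $\nabla\lambda$ and the normal variations of the flow solve the same linear equation as $\lambda$, up to cubic terms. We compare solutions by integrating variations along paths of data, as in \cite{Tat} for wave maps and \cite{SZZ2} for surfaces.

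\subsection{Main results}
Let $\cD_\ve$ be the set of Lipschitz maps $F:\R^d\to\R^{d+2}$ such that
\[
\|\pa^2F\|_{\dot H^s}\le\ve,\qquad \cG h=0,\qquad h\text{ is continuous and vanishes at infinity}.
\]
Put $E=\bigcap_{\sigma\ge s+1/2}\dot H^\sigma$. An immersion is \emph{regular} if $\pa F$ and $g^{-1}$ are bounded and $\pa^2F\in\dot H^\sigma$ for all $\sigma\ge s$. A \emph{regular solution} is a family of such immersions solving \eqref{smcf} with $F-F_0\in C^1_tE$. We write $P_\nu$, $\nu\in2^{\mathbb Z}$, for the Littlewood--Paley projections, $f_\nu=P_\nu f$, and $f^\tau=f(\cdot-\tau)$.

\begin{theorem}\label{main}
Let $d\ge2$. There are $\ve_0,C>0$, depending only on $d$, such that the following holds for data in $\cD_\ve$, $\ve\le\ve_0$.

\emph{(i)} Equation \eqref{smcf} has a solution on $\R\times\R^d$ with $F(t)\in\cD_{C\ve}$, $\pa^2F\in C(\R;\dot H^s)$, $\pa_tF\in L^2_{\rm loc}$, and
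\begin{equation}\label{mainb}
\sum_\nu\Big(\nu^{2s}\|\pa^2F_\nu\|_{L^\infty L^2}^2+\nu^{-1}\|\pa^2F_\nu\|_{L^4L^\infty}^2\Big)\le C\|\pa^2F_0\|_{\dot H^s}^2 .
\end{equation}
Moreover $\sum_\nu\nu^{-2}\|\pa^2F_\nu(t)\|^2_{L^\infty}\to0$ as $|t|\to\infty$.

\emph{(ii)} If $F_0$ is regular, then $F$ is a regular solution, and every regular solution with this datum is a reparametrization of $F$.

\emph{(iii)} If $d\ge3$, then $F$ is the unique limit of regular solutions, and two such solutions satisfy
\[
\sup_{t\in\R}\|F(t)-F'(t)\|_{L^2}\le C\|F_0-F_0'\|_{L^2}.
\]
If $F_0^n-F_0\to0$ in $H^{s+2}$, then $F^n-F\to0$ in $L^\infty(\R;H^{s+2})$.

\emph{(iv)} If $d=2$, then \emph{(iii)} holds on each interval $[-T,T]$ for data with $\|\pa^2F_0\|_{\dot H^{1/3}}\le R$, where $R$ is arbitrary. Here $L^2$, $H^{s+2}$ and $C$ are replaced by $\dot H^{1/4}$, $\dot H^{1/4}\cap\dot H^{7/3}$ and $e^{C(1+TR^6)}$.
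\end{theorem}

The gauge condition on the data can be arranged.

\begin{corollary}\label{cor}
For small $\ve$, each of the following initial submanifolds has a parametrization in $\cD_{C\ve}$, so that Theorem \ref{main} applies:
\begin{itemize}
\item[(a)] an immersion with $\|h_0\|_{\dot B^{d/2}_{2,1}}+\|\pa^2F_0\|_{\dot H^s}\le\ve$;
\item[(b)] an immersion with $F_0-(x,0)\in H^{s+2}$ and $\|h_0\|_{L^\infty}+\|\pa^2F_0\|_{\dot H^s}\le\ve$;
\item[(c)] a smooth, complete, connected, noncompact surface in $\R^4$ with $\int|\lambda|^2d\mu_g\le\ve^2$.
\end{itemize}
In case \emph{(c)} the solution is smooth for all time if $\nabla^k\lambda\in L^2$ initially for every $k$.
\end{corollary}

\begin{remark}
The data of \cite{LSZZ,SZZ1} satisfy (a). Uniqueness for rough data means uniqueness among limits of regular solutions, in the weak norms stated in (iii) and (iv). For $d=2$ we claim no uniqueness at the critical regularity, where by \cite{SZZ2} the smooth flow has no continuous extension. The exponent $1/3$ in (iv) is larger than $\varrho_c$. What is new in (iv) is that it is global and needs only $L^2$ smallness.
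\end{remark}

Both results rest on an a priori estimate. Put $[\mu,\nu]=\min(\mu/\nu,\nu/\mu)$. For a positive weight with $\omega_\nu\le\omega_{2\nu}\le2^{3/8}\omega_\nu$, put $\|f\|_\omega^2=\sum\omega_\nu^2\nu^{2s}\|f_\nu\|_{L^2}^2$. We consider complex tensors $v$ of rank at most three, with $v\in C^1_t\dot H^\sigma$ for all $\sigma\ge s+\frac14$, which solve
\begin{equation}\label{lin}
D_tv=i\Delta^Av+\cQ*v+\cC(v).
\end{equation}
Here $\cC(v)$ is zero or a sum of terms $\lambda*\lambda*v$ in which any factor may be conjugated.

\begin{theorem}\label{apr}
There is $\ve_1>0$ with the following property. Let $F$ be a regular solution on $[0,T]$ with $F(t)\in\cD_{\ve_1}$. Then \eqref{mainb} holds on $[0,T]$, and
\begin{equation}\label{wt}
\sup_t\|\pa^2F(t)\|_\omega\lesssim\|\pa^2F_0\|_\omega .
\end{equation}
Let $v$ solve \eqref{lin}. If $d=2$ and $\cC\ne0$, assume that $T^{1/6}\|\lambda(0)\|_{\dot H^{1/3}}\le\ve_1$. Then
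\begin{equation}\label{linb}
\|v_\rho\|_{L^\infty L^2}\lesssim\sum_\mu[\mu,\rho]^{s+2/5}\|v_\mu(0)\|_{L^2}.
\end{equation}
In particular $\|v\|_{L^\infty\dot H^\sigma}\lesssim_\sigma\|v(0)\|_{\dot H^\sigma}$ for $|\sigma|<s+\frac25$. No constant depends on $T$.
\end{theorem}

The proof is a bootstrap with frequency envelopes \cite{Tao}. We may assume $\lambda(0)\neq0$. Set
\[
c_\rho=\sum_\mu[\mu,\rho]^{1/100}\mu^s\|\lambda_\mu(0)\|_{L^2},\qquad
\sd_\rho=\sum_\mu[\mu,\rho]^{s+2/5}\|v_\mu(0)\|_{L^2}+\eta\rho^{-s-1/4},
\]
where $\eta>0$ is arbitrary. A \emph{basic wave} of frequency $\rho$ is a component of $\rho^sc_\rho^{-1}\lambda_\rho$ or of $\sd_\rho^{-1}v_\rho$. Let $b=d-\frac12$. For basic waves $u,u'$ of frequencies $\rho\ge\mu$ we assume
\begin{align}
\|u\|_{L^\infty L^2}&\le M,\tag{B1}\\
\iiint|x-y|^{-b}|u(t,x)|^2|u'(t,y)|^2\,dx\,dy\,dt&\le M\mu^{b-1}\rho^{-1}&&\text{if }\mu\le\rho/C_0,\tag{B2}\\
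\|u^\tau\bar u'\|_{L^2\dot H^{1/2-s}}&\le M\rho^{1/2}\la\rho\tau\ra^d&&\text{if }\mu\ge\rho/C_0.\tag{B3}
\end{align}
We choose the dyadic number $C_0\ge2^{10}$ first, then $M$, then $\ve_1$. Sections \ref{sE}--\ref{sB} improve these bounds, and Section \ref{sG} proves the main results.

\section{Preliminaries}

\subsection{Notations}
We write $\tilde f_\nu=\chi(D/\nu)f_\nu$, with $\chi$ in a bounded subset of $C_c^\infty$. The letter $\cR$ denotes Fourier multipliers with $|\pa^k\cR(\xi)|\lesssim_k|\xi|^{-k}$, uniformly in all parameters. Finite sums of terms of the same type are suppressed. With $\Phi_\nu=\nu^d\la\nu y\ra^{-10d}$ we have
\begin{equation}\label{Phi}
|\tilde f_\nu|^2\lesssim\Phi_\nu*|f_\nu|^2,\qquad
\nu^{-1/2}\Phi_\nu^\tau+\Phi^\tau_\nu*|y|^{-b}\lesssim\la\nu\tau\ra^b(|y|+\nu^{-1})^{-b}.
\end{equation}
A \emph{wave} of frequency $\rho$ is $\chi(D/\rho)u$ with $u$ a basic wave of frequency $\rho$. For $x\in\R^d$ put
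\[
\|f\|_x^2=\int|f(y)|^2|x-y|^{-b}dy .
\]

\subsection{Products and changes of variables}
Let $\cM=L^\infty\cap\dot B^{d/2}_{2,\infty}$ and $\cB=\dot B^{d/2}_{2,1}$. Both $\cM$ and $\mathbb C+\cB$ are algebras, stable under smooth functions. Let $\|\cdot\|_X$ be the norm of $L^2$, the norm of the Lorentz space $L^{4d,4}$, or $\|\cdot\|_x$. In each case $\|(\Phi_\kappa*|f|^2)^{1/2}\|_X\lesssim\|f\|_X$. The Cauchy--Schwarz inequality thus gives
\begin{align}
\|P_\kappa\cR(f'f)\|_X&\lesssim\min(\|f'\|_{L^\infty},\kappa^{d/2}\|f'\|_{L^2})\|f\|_X,\label{Xp}\\
\|P_\kappa(wf_\nu)\|_X&\lesssim\min(1,(\kappa/\nu)^{d/2})\|w\|_\cM\|f_\nu\|_X .\label{Xm}
\end{align}
For $X=L^2$ the minimum in \eqref{Xm} improves to $[\kappa,\nu]^{d/2}$. Hence $\cM$ acts on $\dot B^\sigma_{2,r}$ for $|\sigma|<d/2$. By duality, $\cB$ also acts on $\dot B^{-d/2}_{2,\infty}$. We use the standard product laws
\begin{equation}\label{prod}
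\dot H^s\cdot\dot H^s\subset\dot B^{s-1}_{2,\infty},\qquad
\dot B^{\sigma_1}_{2,\infty}\cdot\dot H^{\sigma_2}\subset\dot H^{\sigma_1+\sigma_2-d/2}\quad(\sigma_j<\tfrac d2,\ \sigma_1+\sigma_2>0).
\end{equation}

\begin{lemma}\label{comp}
Let $\Psi$ be bi-Lipschitz. Suppose that $\pa\Psi\in\cM$, or that $F_1=F_2\circ\Psi$ for immersions with $\pa F_j\in\cM$ and $g_j^{-1}$ bounded. Then $\|f\circ\Psi\|_{\dot H^\sigma}\approx\|f\|_{\dot H^\sigma}$ for $0\le\sigma<\frac d2+1$.
\end{lemma}

\begin{proof}
For $\sigma\le1$ interpolate between $L^2$ and $\dot H^1$. In both cases $w_1\pa(f\circ\Psi)=(w_2\pa f)\circ\Psi$ for matrices $w_j\in\cM$ with left inverses in $\cM$. In the second case this is the invariance of the tangential gradient $\nabla^\Sigma f=g^{\alpha\beta}\pa_\alpha f\,F_\beta$. Since $\cM$ acts on $\dot H^{\sigma-1}$, we can pass from $\sigma-1$ to $\sigma$.
\end{proof}

\subsection{The general form of the equations}
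Until Section \ref{sG} we write $\ve=\ve_1$. The letter $w$ denotes smooth functions of $(\pa F,m)$, and $w_0$ smooth functions of $h$. Put
\[
q=(\pa h,A),\qquad \ff=(\pa^2F,\pa m,\lambda,q),
\]
together with their conjugates. By \eqref{str},
\begin{equation}\label{fw}
\ff=w\cdot(\lambda,\bar\lambda,q),\qquad \pa w=w\cdot\ff .
\end{equation}
For $\mu\le\nu$, let $\Pi_{\mu\nu}$ denote any of the products
\[
\widetilde{\pa^2F}_\mu\cdot\widetilde{\pa^2F}_\nu,\qquad
\widetilde{\pa m}_\mu\cdot\widetilde{\pa\bar m}_\nu,\qquad
\tilde\lambda_\mu\tilde{\bar\lambda}_\nu,
\]
or their conjugates. Such a product has frequency $\lesssim\nu$, and frequency $\sim\nu$ if $\mu\le\nu/8$.

\begin{lemma}\label{metric}
For $F\in\cD_\ve$ we have $h=\sum_\nu h^{(\nu)}$ with $h^{(\nu)}=\nu^{-2}\sum_{\mu\le\nu}\cR\Pi_{\mu\nu}$. Moreover
\begin{equation}\label{hB}
\|h\|_\cB\lesssim\|\pa^2F\|_{\dot H^s}^2,\qquad \|\pa^2F\|_{\dot H^\sigma}\approx\|H\|_{\dot H^\sigma}\quad(s\le\sigma\le s+\tfrac25).
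\end{equation}
\end{lemma}

\begin{proof}
Decompose both factors in \eqref{ell} dyadically. If $\mu\le\nu/8$, then $\Delta^{-1}$ produces $\nu^{-2}$. For $\mu>\nu/8$ polarize the identity
\[
2(G_{\alpha\gamma}\cdot G_{\beta\gamma}-\Delta G\cdot G_{\alpha\beta})=\Delta k_{\alpha\beta}-\pa_\alpha\cG_\beta k-\pa_\beta\cG_\alpha k,\qquad k_{\alpha\beta}=G_\alpha\cdot G_\beta,
\]
which holds for every map $G$. The contribution of this pair to $h$ is then $\cR(\pa F_\mu\cdot\pa F_\nu)$, as required. With $a_\nu=\nu^s\|\pa^2F_\nu\|_{L^2}$, Bernstein's inequality gives $\|h^{(\nu)}\|_\cB\lesssim\sum_{\mu\le\nu}(\mu/\nu)a_\mu a_\nu$. The series therefore converges in $\cB$, and it equals $h$ by Liouville's theorem. Finally $\Delta F$ is normal, so $\Delta F=H+wh\,\pa^2F$ with $w$ a function of $\pa F$. The last term is perturbative.
\end{proof}

\begin{lemma}\label{frame}
A regular solution in $\cD_\ve$ has a smooth frame with $\pa_\alpha A_\alpha=0$, $\|\pa m\|_{\dot H^s}\lesssim\ve$ and $\pa_tm\in C_tE$. We have $A=\sum A^{(\nu)}$ with $A^{(\nu)}=\nu^{-1}\sum_{\mu\le\nu}\cR\Pi_{\mu\nu}$. With $q^{(\nu)}=(\pa h^{(\nu)},A^{(\nu)})$ and $X$ as above,
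\begin{gather}
\|P_\kappa(wq^{(\nu)})\|_X\lesssim\ve\min(1,(\kappa/\nu)^{3/4})\|\ff_\nu\|_X,\label{qX}\\
\nu^s\|\ff_\nu\|_{L^2}\lesssim\sum_\mu[\mu,\nu]^{1/2}\mu^s\|\lambda_\mu\|_{L^2}.\label{f2}
\end{gather}
\end{lemma}

\begin{proof}
The space-time curvature $\mathsf F$ of the normal bundle is a closed two-form that does not depend on the frame. Its components are $w\,\pa^2F\,\pa^2F$ and $w\,\pa\pa_tF\,\pa^2F$, with $w$ depending only on $\pa F$. Define $A_\beta=\Delta^{-1}\pa_\alpha\mathsf F_{\alpha\beta}$ and $B=\Delta^{-1}\pa_\alpha\mathsf F_{\alpha t}\in C_tE$. This one-form has exterior derivative $\mathsf F$, so a rotation of any smooth frame realizes it.

If $d\ge3$, then \eqref{prod} gives $\|A\|_{\dot H^s}\lesssim\ve^2$. If $d=2$, the $L^1$ bound on the curvature gives $\|m\|_{BMO}\lesssim\|\pa m\|_{L^{2,\infty}}\lesssim\ve$, and $A\in L^r$ for $r>2$. Let $\mathbb P$ be the Leray projection, so that $A=-\frac12\Im[\mathbb P,\bar m]\cdot\pa m$. The Coifman--Rochberg--Weiss theorem \cite{CRW} bounds this commutator on $L^r$ by $C\|m\|_{BMO}$, uniformly for $2<r\le3$. Hence $\|A\|_{L^r}\lesssim\ve(\|A\|_{L^r}+\|\pa^2F\|_{L^r})$. Absorbing and letting $r\downarrow2$ gives $\|A\|_{L^2}\lesssim\ve^2$.

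In all dimensions \eqref{str} now reads $\pa m=\Omega m$ with $\|\Omega\|_{\dot H^s}\lesssim\ve$. The Leibniz rule in $\dot W^{\sigma,d/(\sigma+1)}$, with $\sigma$ raised from $0$ to $s$ in steps of at most one, gives $\|\pa m\|_{\dot H^s}\lesssim\ve$. Higher regularity follows in the same way. In particular $\|w\|_\cM\lesssim1$.

The formula for $A^{(\nu)}$ follows from \eqref{ell}, since a Jacobian $\pa_\alpha f'\pa_\beta f-\pa_\beta f'\pa_\alpha f$ equals $\pa_\beta(f\pa_\alpha f')-\pa_\alpha(f\pa_\beta f')$. Apply \eqref{Xp}, with the low-frequency factor in $L^\infty$ if $\mu\le\nu/8$ and in $L^2$ otherwise. This gives $\|P_\kappa q^{(\nu)}\|_X\lesssim\ve(\kappa/\nu)^{d/2}\|\ff_\nu\|_X$ for $\kappa\lesssim\nu$, and \eqref{Xm} yields \eqref{qX}. For $X=L^2$ there is a further factor $(\nu/\kappa)^{d/2}$ when $\kappa>\nu$. By \eqref{fw}, the bounded sequence $a_\nu=\nu^s\|\ff_\nu\|_{L^2}$ then satisfies
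\[
a_\kappa\lesssim\sum_\nu[\kappa,\nu]^{3/4}\big(\nu^s\|\lambda_\nu\|_{L^2}+\ve a_\nu\big).
\]
Iterating this inequality proves \eqref{f2}.
\end{proof}

For a divergence-free field $Z$ we have
\[
\pa_\alpha(V^\gamma\pa_\gamma Z_\alpha)=\pa_\gamma(Z_\alpha\pa_\alpha V^\gamma)-\pa_\alpha(Z_\alpha\pa_\gamma V^\gamma).
\]
Apply $\cG$ to the first equation in \eqref{evgA}, and use this identity with $Z_\alpha=h_{\alpha\beta}-\frac12\delta_{\alpha\beta}\operatorname{tr}h$. We get
\begin{equation}\label{V}
\pa V=\cR\big(\Im(\psi\bar\lambda)+h\,\pa V\big),\qquad\text{hence}\qquad \|V\|_{\dot B^s_{2,\infty}}\lesssim\ve^2 ,
\end{equation}
by \eqref{prod} and a Neumann series. The right side of the second equation in \eqref{evgA} equals $\nabla_\gamma\Re(\bar\lambda^\gamma_\alpha\psi)-\frac12\pa_\alpha|\psi|^2$. Taking the divergence of that equation, with $Z=A$, gives
\begin{equation}\label{U}
U=\cR(w_0\lambda\bar\lambda)+|D|^{-1}\cR(w_0\,\pa h\,\lambda\bar\lambda+A\,\pa V).
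\end{equation}
In components, \eqref{lin} becomes
\begin{equation}\label{lin2}
\pa_tv=\cL v+\mathsf b\cdot\pa v+Qv+\cC(v),\qquad \cL=i\pa_jg^{jk}\pa_k+W^j\pa_j-iU .
\end{equation}
The coefficients $g$, $W=V-2g^{-1}A$ and $U$ are real and act identically on all components. The others are matrices of the form
\[
\mathsf b=w_0\,\pa h,\qquad Q=w_0\cdot(\pa q,\ q\,q,\ \pa V,\ \cQ).
\]

\section{Nonlinear estimates}

We now assume (B1)--(B3). In Sections 3--\ref{sM} implicit constants may depend on $C_0$ and $M$. Note that $\sum c_\nu^2\lesssim\ve^2$. Put $\rho_-=C_0^{-4}\rho$ and $\rho_+=C_0^4\rho$. A frequency is \emph{near} $\rho$ if it lies in $[C_0^{-2}\rho,C_0^2\rho]$.

\subsection{Preliminary estimates from the bootstrap assumptions}
Let $u,u'$ be waves of frequencies $\rho\ge\mu$. By \eqref{Phi}, (B2) holds for these waves too, and it implies
\begin{equation}\label{unb}
\|u^\tau u'\|_{L^2L^2}\lesssim\la\mu\tau\ra^{b/2}\mu^{s+1/2}\rho^{-1/2}\qquad(\mu\le\rho/C_0).
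\end{equation}
Together with (B3), this gives for all $\mu\le\rho$
\begin{equation}\label{all}
\|u^\tau\bar u'\|_{L^2\dot H^{1/2-s}}\lesssim\la\mu\tau\ra^d\rho^{1/2}(\mu/\rho)^{s+1/2}.
\end{equation}
In particular $\|\tilde\lambda_\mu\tilde{\bar\lambda}_\nu\|_{L^2\dot H^{s+1/2}}\lesssim\mu^{1/2}c_\mu c_\nu$ for $\mu\le\nu$.

\begin{lemma}\label{L4}
The functions $f=\ff$ and $f=\pa w$ satisfy
\[
\nu^s\|f_\nu\|_{L^\infty L^2}+\nu^{-1/4}\|f_\nu\|_{L^4L^{4d,4}}+\nu^{-1/2}\|f_\nu\|_{L^4L^\infty}\lesssim c_\nu .
\]
\end{lemma}

\begin{proof}
The first bound follows from \eqref{f2}. The second holds for $\lambda$, because $\dot H^{s+1/2}\subset L^{2d,2}$. By \eqref{fw}, \eqref{Xm} and \eqref{qX}, the bounded sequence $a_\nu=\nu^{-1/4}\|\ff_\nu\|_{L^4L^{4d,4}}$ satisfies $a_\kappa\lesssim c_\kappa+\ve\sum[\kappa,\nu]^{1/4}a_\nu$. Hence $a_\kappa\lesssim c_\kappa$. The third bound follows by Bernstein's inequality. For $\pa w$ use \eqref{fw} and \eqref{Xm}.
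\end{proof}

Define
\[
\Xi_\rho=\sum_{\nu\ge\rho_+}|\lambda_\nu|^2,\qquad
\fK_\rho(t,x)=\rho\sum_{\nu\le\rho_-}\nu^{-1/2}\|\ff_\nu(t)\|_x^2+\rho^{1/2}\big(|y|^{-b}*\Xi_\rho\big)(t,x).
\]
This is the convolution of $|y|^{-b}$ with a nonnegative function. Hence $\Phi_\kappa*\fK_\rho\lesssim\fK_\rho$ for every $\kappa$.

\begin{lemma}\label{Kato}
If $u$ is a wave of frequency near $\rho$, then
\[
\iint\fK_\rho|u^\tau|^2\lesssim\ve^2\la\rho\tau\ra^b,\qquad
\|\tilde\ff_\mu u\|_{L^2L^2}\lesssim(\mu/\rho)^{1/4}c_\rho\quad(\mu\le\rho_-).
\]
\end{lemma}

\begin{proof}
By \eqref{Phi} we may take $\tau=0$. The contribution of $\Xi_\rho$ is bounded by (B2). For $\kappa\le\rho_-$, \eqref{fw} gives
\[
\ff_\kappa=P_\kappa\Big(\sum_{\nu\le16\rho_-}w\lambda_\nu+\sum_{\nu\le\rho_-}wq^{(\nu)}+z\Big),\qquad
z=\sum_{\nu>16\rho_-}w_{\sim\nu}\lambda_\nu+\sum_{\nu>\rho_-}wq^{(\nu)},
\]
where $\lambda$ may be conjugated. Each term of $z$ is quadratic, and Lemma \ref{L4} gives $\|z\|_{L^2L^{2d,2}}\lesssim\rho^{-1/2}c_\rho^2$. By \eqref{Phi} and H\"older's inequality in Lorentz spaces,
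\[
\sum_\kappa\kappa^{-1/2}\|z_\kappa\|_x^2\lesssim\int|z(y)|^2|x-y|^{1-d}dy\lesssim\|z\|_{L^{2d,2}}^2 .
\]
The same inequality shows that $a_\kappa=\kappa^{-1/4}\|\ff_\kappa\|_x$ is square summable. By \eqref{Xm} and \eqref{qX}, at each $(t,x)$,
\[
a_\kappa\lesssim\sum_{\nu\le16\rho_-}[\kappa,\nu]^{1/4}\nu^{-1/4}\|\lambda_\nu\|_x+\ve\sum_{\nu\le\rho_-}[\kappa,\nu]^{1/4}a_\nu+\kappa^{-1/4}\|z_\kappa\|_x .
\]
Schur's test gives, for $\theta=0$ and $\theta=1/4$,
\[
\sum_{\kappa\le\rho_-}(\kappa/\rho)^\theta a_\kappa^2\lesssim\sum_{\nu\le16\rho_-}(\nu/\rho)^\theta\nu^{-1/2}\|\lambda_\nu\|_x^2+\|z(t)\|_{L^{2d,2}}^2 .
\]
Multiply by $\rho|u(t,x)|^2$ and integrate. Since $b-1=2s+\frac12$, (B1) and (B2) bound the result by $\sum_{\nu\le\rho}(\nu/\rho)^\theta c_\nu^2+c_\rho^4$. The choice $\theta=0$ proves the first claim. The choice $\theta=1/4$ proves the second, because $|\tilde\ff_\mu(x)|^2\lesssim\mu a_\mu^2$.
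\end{proof}

\begin{lemma}\label{Pi}
We have $\|\Pi_{\mu\nu}\|_{L^2\dot H^{s+1/2}}\lesssim(\mu\nu)^{1/4}c_\nu^2$. Consequently
\begin{equation}\label{qB}
\|q\|_{L^2\cB}\lesssim\ve^2 .
\end{equation}
\end{lemma}

\begin{proof}
Products of $\lambda$ and $\bar\lambda$ were treated after \eqref{all}. For the others we claim that
\begin{equation}\label{para}
\widetilde{\pa^2F}_\nu=\tfrac12(\bar m\tilde\lambda_\nu+m\tilde{\bar\lambda}_\nu)+r_\nu,\qquad
\widetilde{\pa m}_\nu=-g^{-1}\pa F\,\tilde\lambda_\nu+r_\nu,
\end{equation}
where $\|r_\nu\|_{L^4L^2}\lesssim\nu^{-s-1/2}c_\nu$. By \eqref{str}, $r_\nu$ consists of $w\tilde q_\nu$ and of commutators $[\chi(D/\nu)P_\nu,w]\ff$. We use Lemma \ref{L4}. The first term is controlled by
\[
\|q^{(\kappa)}\|_{L^4L^2}\lesssim\kappa^{-1}\sum_{\mu\le\kappa}\|\ff_\mu\|_{L^4L^\infty}\|\ff_\kappa\|_{L^\infty L^2},\qquad \kappa\gtrsim\nu.
\]
The commutator is bounded by
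\[
\nu^{-1}\|\pa w_{\le\nu/16}\|_{L^4L^\infty}\|\ff_{\sim\nu}\|_{L^\infty L^2}+\sum_{\kappa>\nu/16}\|w_\kappa\|_{L^\infty L^2}\|\ff_{\lesssim\kappa}\|_{L^4L^\infty}.
\]
This proves the claim.

If $\mu\le\nu_-$, substitute \eqref{para} into the factor of frequency $\nu$. Lemma \ref{Kato} for the main term and the $L^4L^\infty$ bound for the remainder give $\|\Pi_{\mu\nu}\|_{L^2L^2}\lesssim(\mu/\nu)^{1/4}\nu^{-s}c_\nu^2$.

If $\mu>\nu_-$, substitute \eqref{para} into both factors. Since $m\cdot m=0$, each main term is $w$ times a product of a piece of $\lambda$ and a piece of $\bar\lambda$. It is therefore bounded in $L^2\dot H^{s+1/2}$ as required. The remainders have $L^2L^2$ norm $\lesssim\nu^{-s}c_\nu^2$. This suffices after we project the whole identity to frequencies $\lesssim\nu$.

Finally, $\|q^{(\nu)}\|_{L^2\cB}\lesssim\nu^{1/2}\|q^{(\nu)}\|_{L^2\dot H^{s+1/2}}\lesssim c_\nu^2$.
\end{proof}

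\subsection{Typical nonlinear estimates}
We write $Q\in\cA_\rho$ if
\[
Q=Q_1+Q_2,\qquad |Q_1|\lesssim\fK_\rho,\qquad \|Q_2\|_{L^2\dot H^{s-1/2}}\lesssim\ve^2\rho^{-1/2}.
\]
This class is stable under $P_{\le C\rho}$ and under multiplication by bounded subsets of $L^\infty\cM$. For waves $u,u'$ of frequencies near $\rho$ and any $\zeta\in L^\infty\cM$, Lemma \ref{Kato} and \eqref{all} give
\begin{equation}\label{pair}
\Big|\iint\zeta\,Q\,u^\tau\,\overline{u'^{\tau'}}\Big|\lesssim\ve^2\|\zeta\|_{L^\infty\cM}(1+\rho|\tau|+\rho|\tau'|)^d,\qquad Q\in\cA_\rho .
\end{equation}

We also need a class that is stable under singular integrals. Fix $1<\sfp<d/b$ and put $\|f\|_{x,\sfp}=\||x-\cdot|^{-b}f\|_{L^\sfp}$. We write $Q\in\cP$ if for every $\rho$ we have $Q=Q^-+Q^+$ with
\begin{gather*}
\|Q^-(t)\|_{x,\sfp}\lesssim\rho^{d/\sfp'-1/2}\fK_\rho(t,x),\\
\rho^{-1/2}\|Q^-\|_{L^2\dot H^{s+1/2}}+\rho^{1/2}\|Q^+\|_{L^2\dot H^{s-1/2}}\lesssim\ve^2 .
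\end{gather*}
Since $|y|^{-\sfp b}$ is a Muckenhoupt $A_1$ weight, $\cP$ is stable under $\cR$. It is also stable under multiplication by $L^\infty\cM$. H\"older's inequality gives $|Q^-_{\le C\rho}(x)|\lesssim\rho^{1/2-d/\sfp'}\|Q^-\|_{x,\sfp}$, so
\begin{equation}\label{PA}
Q\in\cP\quad\Longrightarrow\quad Q_{\le C\rho}\in\cA_\rho,\qquad \|Q_\rho\|_{L^2\dot H^{s-1/2}}\lesssim\ve^2\rho^{-1/2}.
\end{equation}

\begin{proposition}\label{coef}
\emph{(a)} $\rho\,\pa h\in\cA_\rho$ for every $\rho$.

\emph{(b)} $\pa q$, $q\,q$, $\cQ$, $\pa V$ and $\pa W$ belong to $\cP$.

\emph{(c)} $\pa_tP_{\le C\rho}g^{-1}\in\cA_\rho$.
\end{proposition}

\begin{proof}
(a) Put $a_\nu=\nu^{-1/4}\|\ff_\nu\|_x$. If $\mu\le\nu/8$, the corresponding term of $\pa h^{(\nu)}(x)$ is bounded by
\[
\nu^{-1}\Phi_\nu*|\tilde\ff_\mu\tilde\ff_\nu|\lesssim(\mu/\nu)^{1/2}a_\mu a_\nu .
\]
If $\mu>\nu/8$, it is bounded by $\nu^{-2}\sum_{\kappa\lesssim\nu}\kappa\,\Phi_\kappa*|\tilde\ff_\mu\tilde\ff_\nu|\lesssim a_\mu a_\nu$. Thus $\rho\sum_{\nu\le\rho_-}|\pa h^{(\nu)}|\lesssim\fK_\rho$. For $\nu>\rho_-$, Lemma \ref{Pi} gives $\|\pa h^{(\nu)}\|_{L^2\dot H^{s-1/2}}\lesssim\nu^{-3/2}c_\nu^2$.

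(b) Minkowski's inequality and \eqref{Phi} give $\||\tilde\ff_\nu|^2\|_{x,\sfp}\lesssim\nu^{d/\sfp'}\|\ff_\nu\|_x^2$. By Cauchy--Schwarz,
\[
\sum_{\mu,\nu\le\rho_-}\|\tilde\ff_\mu\tilde\ff_\nu\|_{x,\sfp}\lesssim\rho^{d/\sfp'-1/2}\fK_\rho(x).
\]
For $\pa q$, $q\,q$ and $\cQ$, let $Q^-$ collect the terms in which both factors have frequency at most $\rho_-$. The weighted bound then holds, and it remains to check the Sobolev bounds.

For $\pa q=\sum\pa q^{(\nu)}$ they follow from Lemma \ref{Pi}. For $q\,q$, put one factor in $L^2\cM$ by \eqref{qB}, and use
\[
\rho^{-1/2}\|q_{\le\rho_-}\|_{L^\infty\dot H^{s+1/2}}+\rho^{1/2}\|q_{>\rho_-}\|_{L^\infty\dot H^{s-1/2}}\lesssim\ve .
\]
For $\cQ$, Lemma \ref{Pi} handles $Q^-$ and the terms of $Q^+$ with $\mu\le\nu/8$. For $\mu\sim\nu$ we use Codazzi, which says that $\pa_\gamma\lambda_{\alpha\beta}-\pa_\alpha\lambda_{\gamma\beta}=q\lambda$ up to factors $w_0$. Hence
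\[
P_\nu\lambda_{\alpha\beta}=\pa_\alpha(\Delta^{-1}\pa_\gamma P_\nu\lambda_{\gamma\beta})+z_\nu,\qquad \|z_\nu\|_{L^2L^2}\lesssim\ve^3\nu^{-s-1},
\]
by \eqref{qB}. The gradient parts form a Jacobian, which is $\nu^{-1}\pa\Pi_{\mu\nu}$. In the other terms, one factor is $z_\nu$ or $z_\mu$ and the other is $O(\ve\nu^{1/2})$ in $L^\infty L^{2d}$. Since $L^{2d/(d+1)}\subset\dot H^{-1/2}$, all these terms are $O(\ve^2\nu^{-1/2})$ in $L^2\dot H^{s-1/2}$. We can sum over $\nu>\rho_-$.

The map $f\mapsto\cR(hf)$ has norm $O(\ve^2)$ for $\|\cdot\|_{x,\sfp}$ and on $\dot H^{s\pm1/2}$. The Neumann series for \eqref{V} therefore gives $\pa V\in\cP$. Then $\pa W=\pa V+w_0\pa q+w_0q\,q\in\cP$.

(c) By \eqref{evgA}, $\pa_tg^{-1}-V\cdot w_0\pa h\in\cP$. By \eqref{V}, $\rho^{-1}V_{\le\rho}$ is bounded in $L^\infty\cM$, so (a) applies to $V_{\le\rho}w_0\pa h$. For the rest use \eqref{qB} and $\|V_{>\rho}\|_{L^\infty\dot H^{s-1/2}}\lesssim\ve^2\rho^{-1/2}$.
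\end{proof}

\subsection{Estimates for $U$}

\begin{lemma}\label{Ulem}
For every $\rho$ we have $U=U^-+U^+$ with
\[
\|U^-_{\le C\rho}\|_{L^2\dot H^{s+1/2}}\lesssim\ve^2\rho^{1/2},\qquad |U^+_\kappa|\lesssim\Phi_\kappa*\Xi_\rho\quad\text{for all }\kappa .
\]
In particular $\rho^{-1}\pa U_{\le C\rho}\in\cA_\rho$.
\end{lemma}

\begin{proof}
In \eqref{U}, $\lambda\bar\lambda$ and $\pa V$ are bounded in $L^\infty\dot B^{s-1}_{2,\infty}$, while $w_0\pa h$ and $A$ are bounded in $L^2\cB$. The second term of \eqref{U} is thus $O(\ve^4)$ in $L^2\dot B^s_{2,\infty}$, and we put it in $U^-$.

Expand the first term in products $\Pi_{\mu\nu}$ of $\lambda$ and $\bar\lambda$. By Lemma \ref{Pi}, those with $\nu\le8\rho_+$ sum to $O(\ve^2\rho^{1/2})$ in $L^2\dot H^{s+1/2}$. Those with $\nu>8\rho_+$ and $\mu\le\nu/8$ sum to $O(\ve^2\rho^{-1/2})$ in $L^2\dot H^{s-1/2}$. Both groups go into $U^-$. The remaining products are bounded pointwise by $C\Xi_\rho$, and they define $U^+$. The last claim follows from \eqref{Phi}.
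\end{proof}

\section{Energy estimate}\label{sE}

Let $\cL_\rho$ be the operator $\cL$ with its coefficients $g^{-1},W,U$ replaced by their projections $G,W_\circ,U_\circ$ under $P_{\le2^7\rho}$.

\begin{lemma}\label{src}
Let $u$ be a basic wave and $u'$ a wave, both with frequencies in $[\rho/C_0,\rho]$. Put $e=(\pa_t-\cL_\rho)u^\tau$. Then
\[
\Big|\iint\zeta\,e\,\overline{u'^{\tau'}}\Big|\lesssim\ve^2\|\zeta\|_{L^\infty\cM}(1+\rho|\tau|+\rho|\tau'|)^{d+1}.
\]
The same holds with $e$ replaced by $\rho^{-1}\pa e$.
\end{lemma}

\begin{proof}
Since $e$ has frequency $\lesssim\rho$, $\rho^{-1}\pa e$ is an average of translates of $e$. So the second claim follows from the first. Write $u^\tau=\sd_\mu^{-1}Sv$, where $S$ is convolution with $k(\cdot-\tau)$ and $k$ is the kernel of $P_\mu$. The waves of $\lambda$ are covered as well, since $\rho^{-s}c_\rho$ also satisfies $\sd_\nu\le[\mu,\nu]^{-s-2/5}\sd_\mu$. Split $v=v^0+v^1$, where $v^0=\sum_{\mu/16\le\nu\le16\mu}v_\nu$. By \eqref{lin2} and the frequency supports,
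\[
\sd_\mu e=[S,\cL_\rho]v^0+S(\mathsf b\cdot\pa+Q_{\le2^7\rho})v^0+S(\cL+\mathsf b\cdot\pa+Q)v^1+S\cC(v).
\]

\emph{Terms with $v^0$.} We have
\[
[S,a]f(x)=-\int_0^1\!\!\int k(y-\tau)\,y\cdot\pa a(x-\theta y)f(x-y)\,dy\,d\theta .
\]
The coefficients $\rho\,\pa G$, $\pa W_\circ$, $\rho^{-1}\pa U_\circ$, $\rho\mathsf b$ and $Q_{\le2^7\rho}$ all belong to $\cA_\rho$. Hence \eqref{pair} bounds the first two terms. The factor $\rho|y|$ costs one more power of $1+\rho|\tau|$.

\emph{Terms with $v^1$.} Consider a term $S(a\,\pa^jv_\nu)$ and put $\Lambda=\max(\mu,\nu)$. Only the frequencies $\sim\Lambda$ of $a$ contribute. Split $U$ as in Lemma \ref{Ulem} at frequency $\Lambda$. Every coefficient other than $U^+$ satisfies
\[
\Lambda^j\|a_{\sim\Lambda}\|_{L^2\dot H^{s-1/2}}\lesssim\ve^2\Lambda^{-1/2},
\]
by \eqref{qB}, \eqref{PA} and Lemma \ref{Ulem}. Pairing with \eqref{all} bounds the term by $\ve^2[\mu,\nu]^{s+1/2}\sd_\nu$, times the stated factors. For $U^+$, note that \eqref{Phi} and (B2) give
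\[
\iint(\Phi_\Lambda*\Xi_\Lambda)\,|u''^{y}|^2\lesssim\ve^2(\kappa/\Lambda)^{2s+1}\la\kappa y\ra^b
\]
for any wave $u''$ of frequency $\kappa\le C_0\Lambda$. Cauchy--Schwarz then gives the same bound, since only $u'$ is translated relative to the coefficient. Finally $\sum_\nu[\mu,\nu]^{s+1/2}\sd_\nu\lesssim\sd_\mu$.

\emph{The term $\cC(v)$.} For a wave $u''$ of frequency $\kappa\sim\nu$ we claim that
\begin{equation}\label{44}
\|\lambda_\nu\|_{L^4L^4}\|u''\|_{L^4L^4}\lesssim\ve,\qquad \sum_\nu\nu^s\|\lambda_\nu\|_{L^4L^4}^2\lesssim\ve^2 .
\end{equation}
If $d\ge3$, then $\frac12-s\le0$, and \eqref{all} gives $\|u''\|_{L^4L^4}^2\lesssim\kappa^s$, which proves the claim. If $d=2$, the inequality $\|n\|_{L^2}\lesssim\|n\|_{L^1}^{1/3}\|n\|_{\dot H^{1/2}}^{2/3}$ gives $\|u''\|_{L^4L^4}^2\lesssim T^{1/6}\kappa^{1/3}$. We prove the case $\cC=0$ of Theorem \ref{apr} first, so we may use its bootstrap bounds for $v=\lambda$. They give $\|\lambda_\nu\|^2_{L^4L^4}\lesssim T^{1/6}\nu^{1/3}\hat c_\nu^2$, where $\hat c_\nu=\sum_\mu[\mu,\nu]^{2/5}\|\lambda_\mu(0)\|_{L^2}$. The assumption on $T$ now yields \eqref{44}.

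Summing \eqref{unb} and \eqref{44} over frequencies gives
\[
\|\lambda\,u''^y\|_{L^2L^2}\lesssim\ve\la\kappa y\ra^{b/2},\qquad \|w_0\lambda\lambda\|_{L^2\dot H^s}\lesssim\ve^2,
\]
whichever factors are conjugated. The first bound and Cauchy--Schwarz treat $S\cC(v_\nu)$ for $\nu$ near $\rho$. For the other $\nu$, only the frequencies $\sim\Lambda$ of $w_0\lambda\lambda$ contribute. The second bound and \eqref{unb} then give $\ve^2[\mu,\nu]^{s+1/2}\sd_\nu$, as before.
\end{proof}

We turn to the balance laws. Let $u$ be a basic wave of frequency $\rho$, or a sum $u_1^\tau+\vartheta u_2$ with $|\vartheta|=1$ and $u_1,u_2$ basic waves of frequencies in $[\rho/C_0,\rho]$. Put $e=(\pa_t-\cL_\rho)u$ and $\pa^j=G^{jk}\pa_k$, and define
\[
n=|u|^2,\qquad p_l=\Im(\bar u\pa_lu),\qquad p^j=G^{jl}p_l,\qquad S^{jk}=2\Re(\pa^ju\,\pa^k\bar u).
\]
Direct computation gives
\begin{align*}
\pa_tn+2\pa_kp^k&=W_\circ\cdot\pa n+2\Re(\bar ue),\\
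\pa_tp_l+\pa_k\big(2\Re(\pa^k\bar u\,\pa_lu)-\tfrac12\pa_l\pa^kn\big)&=W_\circ\cdot\pa p_l+\pa_lW_\circ^k\,p_k-n\,\pa_lU_\circ\\
&\quad-\pa_lG^{jk}\Re(\pa_j\bar u\,\pa_ku)+\Im(\bar e\,\pa_lu+\bar u\,\pa_le).
\end{align*}
Raising the index, we obtain
\begin{equation}\label{bal}
\begin{aligned}
\pa_tn+\pa_k(2p^k-W^k_\circ n)&=\mathsf e^0,\\
\pa_tp^j+\pa_k\big(S^{jk}-W_\circ^kp^j-\tfrac12\pa_l(G^{jl}\pa^kn)\big)&=\rho\,\mathsf e^j+\pa_k\mathsf e^{jk}.
\end{aligned}
\end{equation}
Each of $\mathsf e^0,\mathsf e^j,\mathsf e^{jk}$ is a sum of terms of two kinds. The first kind contains $e$ and is covered by Lemma \ref{src}. The second kind is a translated wave, times a conjugated translated wave, times one of
\[
\rho\,\pa G,\qquad\pa_tG,\qquad\pa W_\circ,\qquad\rho^{-1}\pa U_\circ .
\]
These belong to $\cA_\rho$. Any further factors are $G$, $\rho^{-1}\pa G$ or $\rho^{-1}W_\circ$, which are bounded in $L^\infty\cM$. Thus every error $\mathsf e$ in \eqref{bal} satisfies
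\begin{equation}\label{err}
\Big|\iint\zeta\,\mathsf e\Big|\lesssim\ve^2\|\zeta\|_{L^\infty\cM}\la\rho\tau\ra^{d+1}.
\end{equation}
Take $\zeta=1_{[0,t]}$ in the mass law. For small $\ve$, every basic wave satisfies
\begin{equation}\label{en}
\|u\|_{L^\infty L^2}\le2 .
\end{equation}

\section{Interaction Morawetz estimate}\label{sM}

We apply \eqref{bal} to a pair $u,u'$, with operators $\cL_\rho$ and $\cL_\mu$, in two cases:
\begin{itemize}
\item[(I)] $u=u'=u_1^\tau+\vartheta u_2$ as above, $\mu=\rho$ and $\ell=\rho^{-1}$;
\item[(II)] $u,u'$ are basic waves of frequencies $\rho$ and $\mu\le\rho/C_0$, $\tau=0$ and $\ell\ge\mu^{-1}$.
\end{itemize}
Unprimed quantities belong to $u$ and are evaluated at $x$. Primed quantities belong to $u'$ and are evaluated at $y$. Let $a$ be the convolution of $|\cdot|$ with a normalized Gaussian of width $\ell$. It is convex, and
\begin{gather*}
\|\pa a\|_\cM+\ell\|\pa^2a\|_\cM\le C,\qquad |\pa^2a(z)|\le C(\ell+|z|)^{-1},\\
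\pa^2a\ge c\ell^{-1}I\ \text{ on }|z|\le\ell,\qquad \widehat{a_{jk}}=c\,\xi_j\xi_k|\xi|^{-d-1}e^{-\ell^2|\xi|^2}.
\end{gather*}
From now on $C$ and $c$ depend only on $d$, and $\|n\|_*=\|n\|_{L^2\dot H^{1/2-s}}$.

\begin{proposition}\label{IM}
With $Z^j=\pa^ju\,u'-u\,\pa'^ju'$,
\[
\iiint a_{jk}(x-y)\big(Z^j\bar Z^k+\pa_jn\,\pa_kn'\big)\le C\rho+C_{M}\ve^2\big(\rho\la\rho\tau\ra^{d+1}+\|n\|_*\|n'\|_*\big).
\]
\end{proposition}

\begin{proof}
Put $I(t)=\iint a_j(x-y)(p^jn'-np'^j)$. By \eqref{en}, $|I|\le C\rho$. Differentiating and using \eqref{bal} gives
\begin{align}
\frac{dI}{dt}={}&\iint a_{jk}\big(S^{jk}n'+nS'^{jk}-4p^jp'^k\big)\label{m1}\\
&+\frac12\iint a_{jk}\big(G^{jl}\pa^kn\,\pa_ln'+\pa_ln\,G'^{jl}\pa'^kn'\big)\label{m2}\\
&-\iint a_{jk}(W_\circ^k-W_\circ'^k)(p^jn'-np'^j)+\mathcal E .\label{m3}
\end{align}
The term $\mathcal E$ pairs the errors in \eqref{bal} with convolutions of $\pa a$ or $\pa^2a$ against the densities of the other function. Since $\ell^{-1}\le\mu$, \eqref{err} gives $|\int\mathcal E\,dt|\lesssim\ve^2\rho\la\rho\tau\ra^{d+1}$.

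The term \eqref{m1} equals $\iint a_{jk}(2Z^j\bar Z^k+\pa^jn\,\pa'^kn')$. Convolution with $a_{jk}$ maps $\dot H^{(1-d)/2}$ to its dual. The functions $G-I$ and $G'-I$ are multipliers of norm $O(\ve^2)$ on this space. We may therefore replace $G,G'$ by $I$ in $\pa^jn\,\pa'^kn'$ and in \eqref{m2}, at the cost $\ve^2\|n\|_*\|n'\|_*$. This produces twice the left side of the proposition.

It remains to bound the drift term in \eqref{m3}. Write $\pa W_\circ=Q_1+Q_2$ as in the definition of $\cA_\rho$, and put
\[
\Theta=|D|^{-s-1/2}\big||D|^{s-1/2}Q_2\big|,\qquad \|\Theta\|_{L^2\dot H^{s+1/2}}\lesssim\ve^2\rho^{-1/2}.
\]
For dyadic $\kappa\le\rho$ we have
\begin{equation}\label{osc}
\kappa|(W_\circ-W_{\le\kappa})(x)|+\sup_{|z|\lesssim1/\kappa}|\pa W_{\le\kappa}(x+z)|\lesssim\fK_\rho(x)+\kappa\,\Theta(x).
\end{equation}
For $Q_1$ this follows from $\Phi_\nu*\fK_\rho\lesssim\fK_\rho$. For $Q_2$, the left side divided by $\kappa$ is obtained from $|D|^{s-1/2}Q_2$ by kernels bounded by $C|y|^{s+1/2-d}$. Choose $\kappa\le\mu$ with $\kappa^{-1}\approx\ell+|x-y|$. Then \eqref{osc}, its primed version and the mean value theorem give
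\[
\frac{|W_\circ(x)-W_\circ'(y)|}{\ell+|x-y|}\lesssim\fK_\rho(x)+\fK_\mu(y)+\frac{\Theta(x)+\Theta'(y)}{|x-y|}.
\]
Both $n$ and $\rho^{-1}|p|$ are bounded by a sum $\tilde n$ of terms $|u''^y|^2$, where $u''$ is a wave and $y\in\{0,\tau\}$. Lemma \ref{Kato} gives $\iint\fK_\rho\tilde n\lesssim\ve^2\la\rho\tau\ra^b$. Since $|x|^{-1}\in\dot B^s_{2,\infty}$, \eqref{prod} and \eqref{all} give
\[
\int\sup_y\int\frac{\Theta(x)\tilde n(x)}{|x-y|}\,dx\,dt\lesssim\|\Theta\|_{L^2\dot H^{s+1/2}}\|\tilde n\|_*\lesssim\ve^2 .
\]
The primed terms obey the same bounds. The drift term thus contributes $O(\ve^2\rho\la\rho\tau\ra^b)$.
\end{proof}

In case (I), $n$ has frequency at most $4\rho=4/\ell$. The formula for $\widehat{a_{jk}}$ and convexity show that the left side in Proposition \ref{IM} is at least $c\|n\|_*^2$. For small $\ve$ we conclude that $\|n\|_*^2\le C\rho\la\rho\tau\ra^{d+1}$. Polarizing over $\vartheta\in\{\pm1,\pm i\}$ gives
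\begin{equation}\label{B3i}
\|u_1^\tau\bar u_2\|_{L^2\dot H^{1/2-s}}\le C\rho^{1/2}\la\rho\tau\ra^{(d+1)/2}.
\end{equation}

\section{Bilinear estimate}\label{sB}

In case (II), \eqref{B3i} gives
\[
\Big|\iiint a_{jk}\pa_jn\,\pa_kn'\Big|\le C\|n\|_*\|n'\|_*\le C\rho .
\]
Proposition \ref{IM} therefore yields $\ell^{-1}\iiint_{|x-y|\le\ell}|Z|^2\le C\rho$ for every $\ell\ge\mu^{-1}$. Put $K(z)=\mu\la\mu z\ra^{-b}$. Since $b>1$, summing over dyadic $\ell$ gives $\iiint K(x-y)|Z|^2\le C\rho$.

Let $N=\iiint K(x-y)|u|^2|u'|^2$, which is finite. We have $\Phi_\nu*K\le CK$ for $\nu\ge\mu$. Also $\rho^2|u|^2\le C\Phi_\rho*|\pa u|^2$ and $|\pa u'|^2\le C\mu^2\Phi_\mu*|u'|^2$. Hence
\[
\rho^2N\le C\iiint K|\pa u|^2|u'|^2\le C\iiint K\big(|Z|^2+|u|^2|\pa u'|^2\big)\le C\rho+C\mu^2N .
\]
We fix $C_0$ so that the last term can be absorbed. Then $N\le C\rho^{-1}$, and \eqref{Phi} turns this into (B2) with a constant $C$ in place of $M$.

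\begin{proof}[Proof of Theorem \ref{apr}]
By \eqref{en}, \eqref{B3i} and the preceding argument, (B1)--(B3) imply the same bounds with $M/2$, provided $M$ is large and $\ve_1$ is small.

The best constant in (B1)--(B3) on $[0,T']$ is continuous in $T'$. Indeed, $\pa_t\lambda\in C_t\dot H^\sigma$ for $\sigma\ge s-\frac12$, by Lemma \ref{frame} and \eqref{prod}. We also have $c_\rho\ge c_1[1,\rho]^{1/100}$ and $\sd_\rho\ge\eta\rho^{-s-1/4}$. So the basic waves are uniformly Lipschitz in time with values in $L^2$, and $\la\rho\ra^2\|u\|_{L^2}$ is uniformly bounded. By Bernstein's inequality, the normalized integrals in (B2) and (B3) over a time interval $I$ are then $O(|I|)$ uniformly in the frequencies.

The best constant is at most $1$ at $T'=0$, so the bounds hold on $[0,T]$. Letting $\eta\to0$ proves \eqref{linb}. Lemma \ref{L4} gives \eqref{mainb}. Finally \eqref{wt} follows from $\lambda=\pa^2F\cdot m$, \eqref{Xm}, \eqref{linb} with $v=\lambda$, \eqref{f2} and Schur's test.
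\end{proof}

\section{Global well-posedness in the critical Sobolev space}\label{sG}

\subsection{Construction of the gauge}

\begin{lemma}\label{G1}
If $\|h\|_\cB$ is small, there is a unique small gradient $\pa\varphi\in\cB$ such that $\fG F=F\circ(\mathrm{id}+\varphi)^{-1}$ satisfies the first condition in \eqref{gauge}. If $\|h\|_\cB+\|\pa^2F\|_{\dot H^s}\le\ve$ is small, then
\[
\fG F\in\cD_{C\ve},\qquad \|\pa^2\fG F\|_\omega\lesssim\|\pa^2F\|_\omega .
\]
If $h_*$ is small in $\cB$ and $\cG h_*=0$, then $\|\pa\varphi\|_{\dot H^{s-1/2}}\lesssim\|h-h_*\|_{\dot H^{s-1/2}}$. When the right side is finite we normalize $\varphi\in\dot H^{s+1/2}$. The map $\fG$ then preserves regularity. It also preserves continuous, Lipschitz or smooth dependence on parameters with values in $E$.
\end{lemma}

\begin{proof}
Let $y=x+\varphi$. The new metric, as a function of $x$, is $(\pa y)^{-T}g(\pa y)^{-1}$. By the Piola identity, the gauge condition in $y$ is a divergence-form system in $x$ whose linear part is $\cG h-\Delta\varphi$. It is therefore equivalent to
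\[
\pa\varphi=\cR\big(h+\mathcal N(h,\pa\varphi)\big),
\]
where $\mathcal N$ is analytic and vanishes to second order. The contraction principle in the algebra $\cB$ gives a solution which is analytic in $h$ and satisfies $\|\pa\varphi\|_\cB\lesssim\|h\|_\cB$. The $\dot H^{s-1/2}$ bound follows by comparing the iterates for $h$ and $h_*$, since $\cB$ acts on that space. The solution map commutes with translations, so $\pa^kh\in\cB$ for all $k$ implies the same for $\pa\varphi$. This gives the statements on regularity and parameters.

Lemma \ref{comp}, applied to $\pa F(\pa y)^{-1}$, shows that $\fG F\in\cD_{C\ve}$. The linear maps
\[
\pa^2F\mapsto H\mapsto H\circ y^{-1}\mapsto\pa^2\fG F
\]
are bounded on $\dot H^s$ and $\dot H^{s+2/5}$, by Lemmas \ref{comp} and \ref{metric}. By interpolation they are bounded for $\|\cdot\|_\omega$.
\end{proof}

The next lemma is a continuity argument in the spirit of Uhlenbeck \cite{Uh}.

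\begin{lemma}\label{G2}
Let $\bar F(\theta)$, $0\le\theta\le1$, be a continuous path of regular immersions in $\bar F(0)+E$. There is $\delta>0$, depending only on the path, with the following property. If $F=\bar F(\theta_0)\circ\Psi\in\cD_{\ve_1}$ is regular, then $\fG(\bar F(\theta)\circ\Psi)$ is defined for $|\theta-\theta_0|\le\delta$.
\end{lemma}

\begin{proof}
By \eqref{hB} and Lemma \ref{comp}, $\|\pa^2F\|_{\dot H^{s+1/4}}$ is bounded in terms of the path. Hence so is the norm of $\pa F$ as a multiplier on the algebra $\dot H^{s+1/2}\cap\dot H^{s+5/4}\subset\cB$. For $u=\bar F(\theta)-\bar F(\theta_0)$ we have $\pa_\alpha(u\circ\Psi)=F_\alpha\cdot(\nabla^\Sigma u)\circ\Psi$. By Lemma \ref{comp}, this is small in that algebra when $\delta$ is small. So the metric of $\bar F(\theta)\circ\Psi$ is close to $I$ in $\cB$, and Lemma \ref{G1} applies.
\end{proof}

By the uniqueness in Lemma \ref{G1}, successive applications of Lemma \ref{G2} agree where they overlap.

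\subsection{Regular solutions}\label{sreg}
Let $F_0\in\cD_\ve$ be regular, with $\ve\ll\ve_1$. Let $\bar F$ be the maximal solution of $\pa_t\bar F=JH$ on $[0,T^*)$ given by Proposition \ref{loc}. By Lemma \ref{G2}, it can be reparametrized into the gauge for as long as the reparametrized solution $F$ stays in $\cD_{\ve_1}$. By \eqref{mainb}, $F$ then stays in $\cD_{C\ve}\subset\cD_{\ve_1/2}$. Hence $F$ exists on all of $[0,T^*)$.

Differentiating \eqref{evl} shows that $v=\nabla\lambda$ solves \eqref{lin}, since all commutators have the form $\lambda*\lambda*\nabla\lambda$. Theorem \ref{apr} bounds $\nabla\lambda$ in $\dot H^{s+1/4}\subset L^{4d/3}$ on bounded subintervals of $[0,T^*)$. For $d=2$ we apply it on successive intervals, whose length is uniform because \eqref{wt} bounds $\lambda$ in $\dot H^{1/3}$. Since $\lambda$ is also bounded in $L^d$, Morrey's inequality for $|\lambda|$ bounds $\|\lambda\|_{L^\infty}$. By Proposition \ref{loc}, $T^*=\infty$.

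Negative times are treated by reversing the orientation. Any regular solution becomes a solution of $\pa_t\bar F=JH$ after flowing along its tangential velocity, so it is a reparametrization of $F$. This proves Theorem \ref{main}(ii).

\subsection{Difference estimate}
Let $\sigma_0=0$ and $L=1$ if $d\ge3$. If $d=2$, let $\sigma_0=\frac14$ and $L=e^{C(1+TR^6)}$.

\begin{proposition}\label{diff}
Let $F_0^\theta$, $0\le\theta\le1$, be a path of regular immersions which is $C^1$ with values in $F_0^0+\bigcap_{\sigma\ge\sigma_0}\dot H^\sigma$. Assume that $\|h^\theta_0\|_\cB+\|\pa^2F_0^\theta\|_{\dot H^s}$ is small, and that $h_0^\theta-h_*\in\dot H^{s-1/2}$ with $h_*$ as in Lemma \ref{G1}. If $d=2$, assume also that $\|\pa^2F_0^\theta\|_{\dot H^{1/3}}\lesssim R$. Then the solutions $F^\theta$ with data $\fG F^\theta_0$ satisfy
\[
\sup_{|t|\le T}\|F^1(t)-F^0(t)\|_{\dot H^{\sigma_0}}\lesssim L\int_0^1\|\pa_\theta F_0^\theta\|_{\dot H^{\sigma_0}}\,d\theta .
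\]
\end{proposition}

\begin{proof}
The bounds of Section \ref{sreg} are uniform in $\theta$. By Proposition \ref{loc} and finitely many applications of Lemmas \ref{G1} and \ref{G2}, $F^\theta$ is Lipschitz in $\theta$ in every norm of $C^k([-T,T];E)$. For almost every $\theta$ write
\[
\pa_\theta F=\Re(\phi\bar m)+Y^\gamma F_\gamma,\qquad Y\in E .
\]
The normal part is, up to reparametrization, that of the variation of the solution in Proposition \ref{loc}. So $\phi\in C^1_t\dot H^\sigma$ for $\sigma\ge\sigma_0$. The variation formula for the mean curvature gives
\begin{equation}\label{jac}
D_t\phi=i\Delta^A\phi+i\lambda^{\alpha\beta}\Re(\phi\bar\lambda_{\alpha\beta}).
\end{equation}
This has the form \eqref{lin}. Theorem \ref{apr}, iterated $O(1+TR^6)$ times when $d=2$, and Lemma \ref{comp} give
\[
\|\phi(t)\|_{\dot H^{\sigma_0}}\lesssim L\|\phi(0)\|_{\dot H^{\sigma_0}}\lesssim L\|\pa_\theta F_0^\theta\|_{\dot H^{\sigma_0}} .
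\]
Next, $\pa_\theta g=\mathrm{Lie}_Yg-2\Re(\phi\bar\lambda)$ and $\cG\pa_\theta g=0$. As in \eqref{V}, this gives $\pa Y=\cR(\Re(\phi\bar\lambda)+h\,\pa Y)$. Since $s+\sigma_0>0$ and $|\sigma_0-1|<d/2$, \eqref{prod} yields $\|Y\|_{\dot H^{\sigma_0}}\lesssim\ve\|\phi\|_{\dot H^{\sigma_0}}$. We conclude by integrating in $\theta$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
Let $F_0\in\cD_\ve$, and let $\nu>0$ now be a continuous parameter. The metric of $P_{\le\nu}F_0$ differs from $I+P_{\le\nu}h_0$ by a function of frequency $\lesssim\nu$. Its $L^2$ norm is $\lesssim\|P_{>\nu/8}\pa F_0\|_{L^2}\lesssim\ve\nu^{-d/2}$, so its $\cB$ norm is $\lesssim\ve$. By Lemma \ref{G1}, $\fG P_{\le\nu}F_0$ is a regular element of $\cD_{C\ve}$, and it converges uniformly to $F_0$ as $\nu\to\infty$. Let $F^{[\nu]}$ be its global solution.

\emph{Existence.} The solutions $F^{[\nu]}$ satisfy \eqref{mainb} uniformly. By \eqref{V} and \eqref{PA}, their time derivatives are bounded in $L^\infty\dot B^s_{2,\infty}$ and in $L^2_{\rm loc}$. Along a subsequence, $F^{[\nu]}$ converges locally uniformly to a map $F$, and $\pa F^{[\nu]}$ converges in $C_tL^2_{\rm loc}$. Also $\pa_tF^{[\nu]}$ and $\pa^2F^{[\nu]}$ converge weakly in $L^2_{\rm loc}$. Equation \eqref{smcf} and the condition $\cG h=0$ are linear in these last derivatives, with bounded coefficients depending on $\pa F$. They therefore pass to the limit, and so does \eqref{mainb}.

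By the proof of Lemma \ref{metric}, $h(t)$ is a constant plus an element of $\cB$. The constant vanishes because $\pa F(t)-\pa F_0\in\dot H^s$. Thus $F(t)\in\cD_{C\ve}$. Each dyadic piece of $\pa^2F$ is Lipschitz in time with values in $L^2\cap L^\infty$, and belongs to $L^4L^\infty$. It therefore tends to zero in $L^\infty$ as $|t|\to\infty$. Continuity in $\dot H^s$ and the decay statement follow from \eqref{mainb} by dominated convergence. This proves (i).

\emph{Lipschitz bound.} Assume the hypotheses of (iii) or (iv). Proposition \ref{diff}, applied to the path $\nu\mapsto P_{\le\nu}F_0$, gives for $\nu'\ge\nu$
\begin{equation}\label{cau}
\|F^{[\nu']}-F^{[\nu]}\|_{L^\infty\dot H^{\sigma_0}}\lesssim L\ve\,\nu^{\sigma_0-s-2}.
\end{equation}
So the whole family converges to $F$. If $F_0$ is regular, the path extends to $\nu=\infty$, and $F$ is the solution of Section \ref{sreg}.

Given a second datum with $0<\|F_0-F_0'\|_{\dot H^{\sigma_0}}<\infty$, choose $\nu$ so that this distance equals $\ve\nu^{\sigma_0-s-2}$. Then $\|\pa P_{\le\nu}(F_0-F_0')\|_{L^2}\lesssim\ve\nu^{-d/2}$. The segment from $P_{\le\nu}F_0$ to $P_{\le\nu}F_0'$ thus satisfies the hypotheses of Proposition \ref{diff}. Combining that proposition with \eqref{cau} for both data gives
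\[
\|F-F'\|_{L^\infty\dot H^{\sigma_0}}\lesssim L\|F_0-F_0'\|_{\dot H^{\sigma_0}} .
\]
We choose $\ve_0$ so that this argument applies on $\cD_{C\ve_0}$. Then $F$ is the limit of every sequence of regular solutions whose data lie in that set, converge to $F_0$ in $\dot H^{\sigma_0}$, and are bounded as in (iv) when $d=2$.

\emph{Continuity.} Put $\sigma_1=0$ if $d\ge3$ and $\sigma_1=\frac13$ if $d=2$. A sequence $\pa^2F_0^n$ that converges in $\dot H^{s+\sigma_1}$ is bounded for some norm $\|\cdot\|_\omega$ with $\omega_\nu\ge\nu^{\sigma_1}$ and $\omega_\nu\nu^{-\sigma_1}\to\infty$ as $\nu\to\infty$. By Lemma \ref{G1} and \eqref{wt}, the solutions are bounded in the same norm, uniformly in time. Their high frequencies are therefore uniformly small in $\dot H^{s+2+\sigma_1}$. Their low frequencies converge by the Lipschitz bound. This proves (iii) and (iv). \qed

\subsection{Proof of Corollary \ref{cor}}
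Case (a) is contained in Lemma \ref{G1}.

In case (b), the maps $P_{\le\nu}F_0$, $0\le\nu\le n$, form a continuous path in $(x,0)+E$ starting at the plane. By the commutator bound used above and Bernstein's inequality, their metrics are within $C\ve$ of $I$. By \eqref{hB} and Lemma \ref{comp}, any reparametrization of one of them that lies in $\cD_{\ve_1}$ actually lies in $\cD_{C\ve}$. Lemma \ref{G2} thus yields $P_{\le n}F_0\circ\Psi_n\in\cD_{C\ve}$, with $\Psi_n$ uniformly bi-Lipschitz. After translations, a subsequence of $\Psi_n$ converges locally uniformly to some $\Psi$. The map $F_0\circ\Psi$ satisfies $\cG h=0$ and $\|\pa^2(F_0\circ\Psi)\|_{\dot H^s}\lesssim\ve$. By the proof of Lemma \ref{metric}, its $h$ is a small constant plus a small element of $\cB$. A linear change of variables reduces us to (a).

In case (c) we use the results of M\"uller--\v Sver\'ak \cite[Section 4]{MS}. If $\int|\lambda|^2d\mu_g$ is small, the surface has a conformal parametrization $F_0:\R^2\to\R^4$ with $g=e^{2\varphi}I$, where $\varphi$ is continuous, vanishes at infinity and satisfies $\|\varphi\|_{L^\infty}\le C$. Then $\cG h=0$ and $\Delta F_0=e^{2\varphi}H$, so $F_0\in\cD_{C\ve}$. If all $\nabla^k\lambda$ lie in $L^2$, elliptic regularity for this equation shows that $F_0$ is regular. \qed

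\appendix
\section{Local theory for regular data}

We adapt the arguments of \cite{SS,So} to our noncompact class.

\begin{proposition}\label{loc}
For regular $F_0$, the equation $\pa_tF=JH$ has a unique maximal regular solution. It continues for as long as $\|\lambda\|_{L^\infty}$ stays bounded, with bounds in $E$ depending only on this norm, the time and the datum. If $u=F-F'$ is the difference of two solutions and $\pa u(0)\in H^\infty$, then
\[
\|u(t)-u(0)\|_{H^k}\le C_k\|\pa u(0)\|_{H^{k+2}}\qquad(k\ge1)
\]
on compact time intervals. The constants $C_k$ depend on the bounds for $F$ and $F'$ and on bounds for $\pa u(0)$ in $H^\infty$.
\end{proposition}

\begin{proof}
Extend $J$ by zero on tangent vectors. For $0<\eta\le1$ the system $\pa_tF=(J+\eta)g^{\alpha\beta}F_{\alpha\beta}$ is strongly parabolic, so it is locally solvable in $F_0+E$. Flowing along its tangential velocity gives a solution of $\pa_tF=(J+\eta)H$. For that flow
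\[
D_t\nabla^k\lambda=(i+\eta)\Delta^A\nabla^k\lambda+\sum_{k_1+k_2+k_3=k}\nabla^{k_1}\lambda*\nabla^{k_2}\lambda*\nabla^{k_3}\lambda .
\]
We use Hamilton's inequality \cite[Section 12]{Ham},
\[
\|\nabla^j\lambda\|_{L^{2k/j}}\le C(d,k)\|\lambda\|_{L^\infty}^{1-j/k}\|\nabla^k\lambda\|_{L^2}^{j/k}.
\]
Its proof by integration by parts applies here when $k\ge d$, because all the norms are then finite. Uniformly in $\eta$ we obtain
\[
\frac{d}{dt}\|\nabla^k\lambda\|_{L^2}^2\le C_k\|\lambda\|_{L^\infty}^2\|\nabla^k\lambda\|_{L^2}^2\qquad(k\ge d).
\]
Moreover $|\pa_tg|\lesssim|\lambda|^2$ and $\pa_t|\lambda|\lesssim|\nabla^2\lambda|+|\lambda|^3$. Morrey's inequality and Hamilton's inequality with $k=2d$ bound $\|\nabla^2\lambda\|_{L^\infty}$. These estimates close on a time interval independent of $\eta$. They also persist for as long as $\lambda$ is bounded.

Integrating $\pa_t\Gamma=\lambda*\nabla\lambda$ and its derivatives converts them into bounds for $\pa^kF$, in $L^\infty$ for $k\geq1$ and in $L^2$ for large $k$. The equation has the form $\pa_tF=a(\pa F)\pa^2F$, so Gronwall's inequality then controls $\|\pa^2F\|_{\dot H^s}$ and $F-F_0\in E$. Letting $\eta\to0$ gives a solution. The same estimates with $\eta=0$ give the continuation criterion.

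For the difference, write
\[
\pa_tu=a(\pa F)\pa^2u+\big(a(\pa F)-a(\pa F')\big)\pa^2F' .
\]
By \eqref{prod}, if $\pa u\in\dot H^{\sigma'}$ for all $\sigma'\ge\sigma$, then $\pa_tu\in\dot H^{\sigma'}$ for all $\sigma'\ge\max(\sigma-1,0)$. After finitely many steps, $z=u-u(0)$ is bounded in $C^1_tH^\infty$.

By Taylor's formula, $z$ solves the equation linearized at $F$, with a source that is bounded in $H^{k+1}$ by
\[
C\big(\|\pa u\|_{W^{k+2,4}}^2+\|\pa u(0)\|_{H^{k+2}}\big)\lesssim\|\pa z\|_{L^2}+\|\pa u(0)\|_{H^{k+2}} .
\]
Here we interpolated between $L^2$ and a high Sobolev norm. Write $z=\Re(\phi\bar m)+Y^\gamma F_\gamma$. Up to this source, $\phi$ solves \eqref{jac}, and $\pa_tY$ is a combination of $\phi$, $\nabla\phi$ and $Y$ with smooth bounded coefficients. Covariant energy estimates and Gronwall's inequality for $\|\phi\|_{H^{k+1}}+\|Y\|_{H^k}$ give the stated bound. Uniqueness is the case $u(0)=0$.
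\end{proof}

\end{document}
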